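# Euler equations for interacting particles subject to finite-dimensional environmental noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** A chain of $N$ anharmonic oscillators with a conservative noise is considered. In the usual derivations of hydrodynamics, every site has its own source of randomness. Here the whole chain is driven by the same ten Brownian motions, with arbitrarily small intensity. We prove that local equilibrium propagates, with a polynomial rate, and that the limit is the deterministic compressible Euler system, as long as its solution is smooth. The proof rests on the fact that the spectral gap of $n\ge2$ particles in a common incompressible noise does not depend on $n$. This fact also gives a relaxation rate for point vortices that is independent of their number.

## 1. Introduction

We prove a hydrodynamic limit for the chain of particles

$$
dr_i=(p_i-p_{i-1})\,dt,\qquad dp_i=\big(V'(r_{i+1})-V'(r_i)\big)\,dt+\sqrt{2\gamma}\sum_{\alpha=1}^{2m}R_\alpha^i(p)\circ dB^\alpha_t,\qquad i\in\mathbb Z/N\mathbb Z. \tag{1}
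$$

Here $r_i\in\mathbb R$ is the length of the $i$th spring, $p_i\in\mathbb R$ is a momentum, and $N\ge 8$ is a multiple of 4. The fields $R_\alpha$, defined in Section 2.1, are Lipschitz and local, and they conserve momentum and energy. The number $2m$ of Brownian motions does not depend on $N$, and $m=5$ is admissible.

The classical framework is different. Deriving the Euler equations from Newton's law at fixed density is an open problem of ergodic theory (see [15]). Olla, Varadhan and Yau [13] obtained them, for a gas with bounded velocities, by adding independent random exchanges of momentum throughout the system; see also [8, 11]. The result closest to ours is that of Braxmeier-Even and Olla [2], who treat the chain with one independent Poisson clock on each bond. In these works the number of independent noises grows with $N$.

Coghi and Flandoli [3] studied the opposite situation, in which all particles feel one and the same noise. For Lipschitz mean field interactions they found that the particles become independent only conditionally on the noise, and that the limit equation is stochastic and inviscid. Their question about the singular vortex kernel was answered, on finite time intervals, in [16, 12]. In these results the independence is inherited from the initial condition. This leaves a basic question: can a common noise *produce* the independence that a macroscopic law requires? A hydrodynamic limit is a severe test, since the initial independence is destroyed in a microscopic time. We show that the answer is positive.

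For a tension $\tau$, a velocity $v$ and a temperature $\theta>0$, consider the probability density

$$
\nu(r,p)=Z^{-1}\exp\Big(-\frac{V(r)-\tau r+(p-v)^2/2}{\theta}\Big).
$$

Let $\mathfrak r$ and $\mathfrak e$ be the means of $r$ and $e=p^2/2+V(r)$ under $\nu$. The Euler equations in Lagrangian coordinates are

$$
\partial_t\mathfrak r=\partial_xv,\qquad \partial_tv=\partial_x\tau,\qquad \partial_t\mathfrak e=\partial_x(v\tau). \tag{2}
$$

We fix a smooth solution $(\tau,v,\theta)$ on $[0,T]\times\mathbb T$, with $\mathbb T=\mathbb R/\mathbb Z$ and $\theta>0$. We write $\nu_{t,x}$ for the corresponding density and set

$$
G_t(r,p)=\prod_i\nu_{t,i/N}(r_i,p_i).
$$

System (1) starts from $G_0$, independently of the noise, and $F_t$ denotes its law at time $Nt$. Our main theorem bounds the relative entropy $H(F_t|G_t)$.

**Theorem 1.** *Assume Hypothesis 1 on the sphere $S^2$ and Hypothesis 2, both stated in Section 2. There are an absolute constant $c_*>0$ and a constant $C$, independent of $N$ and $\gamma$, such that for all $\gamma\in(0,1]$ and $t\in[0,T]$*

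$$
H(F_t|G_t)\le C\,e^{Ct/\gamma}\,N^{1-c_*}.
$$

Any fixed $\gamma$ is allowed, and so is $\gamma_N\to0$ with $\gamma_N\log N\to\infty$. In contrast with [3], the limit does not depend on the noise. It also holds conditionally on the Brownian path.

**Corollary 2.** *Let $J\in C^1(\mathbb T)$. Let $\xi$ be a measurable function of finitely many consecutive sites, bounded by a multiple of one plus their energy. Let $\xi_i$ be its translates and $\langle\xi\rangle_{t,x}$ its mean under the product of copies of $\nu_{t,x}$. Then*

$$
\Delta_N:=\Big|\frac1N\sum_iJ(i/N)\,\xi_i(Nt)-\int_{\mathbb T}J(x)\langle\xi\rangle_{t,x}\,dx\Big|
\quad\text{satisfies}\quad \mathbb E\Delta_N\le Ce^{Ct/\gamma}N^{-c_*/2}.
$$

*For fixed $\gamma$ and $t$, one has $\mathbb E[\Delta_N\,|\,B]\to0$ almost surely along $N=4n^k$, whenever $kc_*>2$.*

The choices $\xi=r,p,e$ give the three equations (2).

The source of ergodicity is a property of the noise considered in [3]. Let $\lambda_n$ be the spectral gap of $n$ noninteracting particles on a compact manifold, all transported by the same noise $\sum_k\sigma_k\circ dB^k$. It is defined in (4) below.

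**Theorem 3.** *If the fields $\sigma_k$ are smooth and divergence free, then $\lambda_n=\lambda_2$ for every $n\ge2$.*

Mixing and spectral properties of $n$-point motions, for fixed $n$, are studied in [5, 4]. The uniformity in $n$ comes from an inequality of Haagerup [9], whose connection with spectral gaps of tensor products is well known in representation theory [1, 14]. We claim no novelty for that mechanism, only for its use here.

Theorem 3 applies directly to point vortices with environmental noise, the model of [7] and of the question in [3]. On the sphere it reads

$$
dx_i=\sum_{j\ne i}\Gamma_j\,\frac{x_j\times x_i}{1-x_i\cdot x_j}\,dt+\sqrt{2\gamma}\sum_{k=1}^m\sigma_k(x_i)\circ dB^k_t. \tag{3}
$$

**Theorem 4.** *Assume Hypothesis 1 on $S^2$. Let $N\ge2$, $\gamma>0$ and $\Gamma_1,\dots,\Gamma_N\in\mathbb R$. Suppose that the initial law of (3) has a density $f_0\in L^2$ with respect to the uniform probability on $(S^2)^N$. Then almost surely there are no collisions, and the density at time $t$ satisfies*

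$$
\|f_t-1\|_{L^2}\le e^{-\gamma\lambda_2t}\,\|f_0-1\|_{L^2}.
$$

The proof of Theorem 1 uses Yau's relative entropy method [19], but the usual one-block estimate is not available. With independent noises the Dirichlet form is a sum of $N$ local forms, and the entropy bound makes each of them small. Here there is one global form $\mathcal E$, and the entropy bound gives only $\int_0^T\mathcal E\le C/\gamma$.

We use Theorem 3 to show that local equilibrium fails with probability essentially at most $C_0\mathcal E$, where $C_0$ does not depend on the accuracy required. A failure of size $\delta$ then feeds the entropy per particle at rate $C_0\delta\mathcal E$, while the noise removes it at rate $4\gamma\mathcal E$. For $\delta=\gamma/C_0$ the noise wins. Larger failures are large deviations, and the entropy itself controls them. The treatment of quadratic remainders is in the spirit of [10], and the auxiliary function in Proposition 12 solves a Stein equation [18].

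Three questions remain open: (i) higher dimensions, since our balance needs the number of particles to be of the order of the Euler time; (ii) solutions with shocks; (iii) common noises that are linear in the momenta, and of course the case $\gamma=0$.

Section 2 describes the model, and Section 3 contains the proofs of Theorems 3 and 4. Theorem 1 and Corollary 2 are proved in Section 4. Two static estimates are given in the Appendix.

## 2. Setting of the problem

### 2.1. Assumptions on the noise

Let $\mathcal M$ be a closed Riemannian manifold with normalized volume, and let $\sigma_1,\dots,\sigma_m$ be smooth vector fields on it. We identify vector fields with first order operators. On $\mathcal M^n$, let $\sigma_k^{[n]}$ be the sum of the copies of $\sigma_k$ acting on the $n$ variables, and put

$$
\lambda_n=\inf\Big\{\sum_k\|\sigma_k^{[n]}\psi\|_{L^2}^2:\ \psi\in C^\infty(\mathcal M^n),\ \int\psi=0,\ \|\psi\|_{L^2}=1\Big\}. \tag{4}
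$$

**Hypothesis 1.** The fields $\sigma_k$ are divergence free and $\lambda_2>0$.

**Example 5.** Let $A_1,\dots,A_5$ be an orthonormal basis of the traceless symmetric $3\times3$ matrices. On $S^2$ let

$$
\sigma_k(x)=x\times A_kx.
$$

This is the Hamiltonian field of $\frac12x\cdot A_kx$, so it is divergence free. We show that $\lambda_2\ge1/2$.

Let $\mathcal H_n$ be the space of spherical harmonics of degree $n$. Since $\sigma_k=-A_kx\cdot(x\times\nabla)$, it maps $\mathcal H_n$ into $\mathcal H_{n-1}\oplus\mathcal H_{n+1}$. Thus $\sigma_k=U_k-U_k^*$, where $U_k$ raises the degree by one.

Rotations act orthogonally on the span of the $A_k$. By Schur's lemma, $\sum_kU_kU_k=0$, and $\sum_kU_k^*U_k$ and $\sum_kU_kU_k^*$ act on $\mathcal H_n$ as scalars $u_n$ and $d_n$. For a tangent vector $\zeta$ one has $\sum_k(\sigma_k\cdot\zeta)^2=|\zeta|^2/2$, so $u_n+d_n=n(n+1)/2$. Taking traces gives $(2n+1)u_n=(2n+3)d_{n+1}$. Since $u_0=0$, induction yields

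$$
u_n=\frac{n(n+1)(n+2)}{2(2n+1)},\qquad d_n=\frac{(n-1)n(n+1)}{2(2n+1)}.
$$

Let $\Lambda=(n+1)^{-1}$ on $\mathcal H_n$ and $Z_k=U_k\Lambda+\Lambda U_k^*$. On $\mathcal H_n$, for $n\ge1$,

$$
\sum_k[Z_k,\sigma_k]=2\Big(\frac{u_n}{n+1}-\frac{d_n}{n}\Big)=1,\qquad \sum_kZ_k^2=\frac{u_n}{(n+1)^2}+\frac{d_n}{n^2}\le\frac12 .
$$

Suppose that $\psi$, defined on $S^2\times S^2$, has zero mean in one of the variables, and let $Z_k$ act on that variable. It commutes with the copy of $\sigma_k$ in the other variable. Hence

$$
\|\psi\|^2=\sum_k\langle\psi,[Z_k,\sigma_k^{[2]}]\psi\rangle=2\sum_k\langle Z_k\psi,\sigma_k^{[2]}\psi\rangle\le\sqrt2\,\|\psi\|\Big(\sum_k\|\sigma_k^{[2]}\psi\|^2\Big)^{1/2}.
$$

A general $\psi$ of mean zero splits into its average over the first variable and the remainder. Both parts are of the type just treated, and they are orthogonal for the norm and for the form in (4). Therefore $\lambda_2\ge1/2$.

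We now define the noise in (1), taking $\mathcal M=S^2$. For even $i$, the *block* $i$ is the set $\{i,\dots,i+3\}$. Subtract from its four momenta their mean. A fixed linear isometry identifies the result with a vector $q_i\in\mathbb R^3$.

Let $X_{k,i}$ be the field that moves $q_i$ with velocity $|q_i|\,\sigma_k(q_i/|q_i|)$ and leaves the mean and all other variables fixed. It preserves Lebesgue measure, and the momentum and energy of the block. For $a\in\{0,1\}$, the blocks with $i\equiv2a\pmod 4$ are disjoint; we call them *family $a$*. We set

$$
R_\alpha=\sum_{i\equiv2a\ (\mathrm{mod}\ 4)}X_{k,i},\qquad \alpha=(a,k),
$$

and $R^i_\alpha$ is the $p_i$ component of $R_\alpha$. Thus all the unit vectors $q_i/|q_i|$ of one family are stirred by the same noise on $S^2$.

### 2.2. Assumptions on the potential

**Hypothesis 2.** $V$ is smooth, $V''$ is bounded, and $\liminf_{|r|\to\infty}V''(r)>0$.

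Convexity is not required. Adding a constant, we assume $V\ge1$. Then $e_i=p_i^2/2+V(r_i)$ is comparable to $1+r_i^2+p_i^2$. The mean energy $\bar e=N^{-1}\sum_ie_i\ge1$ is conserved, so each of its moments is bounded uniformly in $N$ and $t$.

### 2.3. Itô formulation and regularization

The fields $X_{k,i}$ and their Itô corrections are homogeneous of degree one in $q_i$ and smooth for $q_i\ne0$. Hence the Itô form of (1) has globally Lipschitz coefficients and a unique strong solution. Its generator is $L+\gamma\sum_\alpha R_\alpha^2$, where

$$
L=\sum_i(p_i-p_{i-1})\,\partial_{r_i}+\big(V'(r_{i+1})-V'(r_i)\big)\,\partial_{p_i}.
$$

In the proofs we multiply $X_{k,i}$ by a smooth function of $|q_i|/\varepsilon$ that vanishes near $0$ and equals $1$ on $[1,\infty)$. The Itô coefficients are Lipschitz uniformly in $\varepsilon$, and they converge uniformly as $\varepsilon\to0$. So the solutions converge. Since relative entropy is lower semicontinuous, it is enough to prove Theorem 1 for the regularized system, for all sufficiently small $\varepsilon$ (depending on $N$), with constants independent of $\varepsilon$. We keep the same notation.

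The regularized system generates a smooth volume preserving flow that preserves the compact level sets of $\bar e$. Hence $F_t$ is a smooth positive density, and

$$
\partial_tF=-NLF+N\gamma\sum_\alpha R_\alpha^2F,\qquad C_N^{-1}e^{-CN\bar e}\le F_t\le C_Ne^{-cN\bar e}, \tag{5}
$$

with constants independent of $\varepsilon$. Integrations by parts below are justified by inserting a compactly supported function of $\bar e$, which commutes with $L$ and $R_\alpha$, and letting it increase to $1$.

### 2.4. Some definitions

We write $\mathbb E$ and $\mathbb P$ for integration under $F_t$, and $\mathbb E_G$ for integration under $G_t$. We set

$$
h(t)=\frac1NH(F_t|G_t),\qquad \mathcal E(t)=\sum_\alpha\int\big|R_\alpha\sqrt{F_t}\big|^2\,dr\,dp .
$$

The operator $\Pi_a$ averages independently over the directions $q_i/|q_i|\in S^2$ of all blocks of family $a$. It is an orthogonal projection in $L^2(dr\,dp)$, and $\Pi_a\bar e=\bar e$.

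A subscript $i$ on a macroscopic quantity means evaluation at $(t,i/N)$. The $r$-marginal of $\nu_{t,x}$ is denoted by $\rho$. The variables

$$
u_i=p_i-v_i,\qquad f_i=V'(r_i)-\tau_i
$$

are centered under $G_t$.

We use an integer $\ell$ with $10\le\ell\le N^{1/4}$. The constants $C,c$ do not depend on $N,\ell,\gamma,\varepsilon$ or $t$. The letter $K$ stands for a quantity $C\ell^{n_0}$, with $n_0$ an absolute constant. All of these may change from line to line.

## 3. Spectral gap of the common noise

### 3.1. The $n$-point motion

*Proof of Theorem 3.* Fix $t>0$. Let $\varphi_t$ be the volume preserving flow of $dx=\sqrt2\sum_k\sigma_k(x)\circ dB^k$. The map $Uf=f\circ\varphi_t$ is a random orthogonal operator on the real Hilbert space of mean zero functions in $L^2(\mathcal M)$. Put $b_n=\|\mathbb E\,U^{\otimes n}\|\le1$.

The semigroup of the $n$-point motion preserves smooth functions. They therefore form a core for its generator $\sum_k(\sigma_k^{[n]})^2$, which is self-adjoint. At time $t$ the semigroup equals $\mathbb E(1\oplus U)^{\otimes n}$. Consequently

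$$
e^{-\lambda_nt}=\max_{1\le j\le n}b_j .
$$

For two random orthogonal operators $U$ and $W$, Haagerup's inequality states that

$$
\|\mathbb E\,U\otimes W\|^2\le\|\mathbb E\,U\otimes U\|\;\|\mathbb E\,W\otimes W\|. \tag{6}
$$

We recall its proof. Take unit vectors with finite Schmidt decompositions $\sum_is_i\,x_i\otimes y_i$ and $\sum_js'_j\,x'_j\otimes y'_j$. The corresponding matrix element of $\mathbb E\,U\otimes W$ is

$$
\mathbb E\sum_{i,j}s_is'_j\langle Ux_i,x'_j\rangle\langle Wy_i,y'_j\rangle .
$$

By the Cauchy–Schwarz inequality, its square is at most the product of $\mathbb E\sum s_is_j'\langle Ux_i,x'_j\rangle^2$ and the analogous term for $W$. The first factor is the matrix element of $\mathbb E\,U\otimes U$ between the unit vectors $\sum s_i\,x_i\otimes x_i$ and $\sum s'_j\,x'_j\otimes x'_j$. The second is treated in the same way, and (6) follows.

Taking $W=U^{\otimes(n-1)}$ gives $b_n^2\le b_2\,b_{2n-2}$ for $n\ge2$. So $b_*=\sup_{n\ge2}b_n$ satisfies $b_*^2\le b_2b_*$, which means $b_*=b_2$. Hence $e^{-\lambda_nt}=\max(b_1,b_2)$ for every $n\ge2$. ∎

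**Lemma 6.** *Let $\psi=\sqrt{F_t}$. If $\varepsilon$ is small enough, depending on $N$, then for $a=0,1$*

$$
\int(\psi-\Pi_a\psi)^2\,dr\,dp\le\frac{\mathcal E(t)}{\lambda_2}+\frac1N .
$$

*Proof.* Fix all variables except the directions of the blocks of family $a$. If all their radii $|q_i|$ are at least $\varepsilon$, then $R_{(a,k)}$ acts on these directions as $\sigma_k^{[N/4]}$, and Theorem 3 applies. The set where some radius is smaller than $\varepsilon$ contributes at most its $F_t$-probability. By (5), this is at most $C_N\varepsilon^3$. ∎

### 3.2. Point vortices

*Proof of Theorem 4.* Let $s_{ij}=1-x_i\cdot x_j=|x_i-x_j|^2/2$. Replace the denominator in (3) by a smooth positive function of $s_{ij}$ that is at least $s_{ij}$ and equals $s_{ij}$ when $s_{ij}\ge\delta$. The drift is now smooth and divergence free. For smooth $f_0$, Theorem 3 gives

$$
\frac{d}{dt}\|f_t-1\|^2=-2\gamma\sum_k\|\sigma_k^{[N]}f_t\|^2\le-2\gamma\lambda_2\|f_t-1\|^2 .
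$$

By density, the claimed estimate holds for the regularized system and all $f_0\in L^2$.

We remove the regularization by the argument of [6, 7]. Let $\Theta=-\sum_{i<j}\log(\delta+s_{ij})$. Applying $\sigma_k^{[N]}$ once or twice to $s_{ij}$ gives $O(s_{ij})$, so the noise terms in Itô's formula for $\Theta$ have coefficients bounded uniformly in $\delta$. The mutual interaction of $x_i$ and $x_j$ does not change $s_{ij}$. The remaining drift terms are bounded by multiples of $|x_i-x_j|^{-1}|x_i-x_l|^{-1}$ with $i,j,l$ distinct, and these functions are integrable.

The uniform law is invariant. Starting from it, $\mathbb E\sup_{s\le t}\Theta$ is therefore bounded uniformly in $\delta$. So the probability that some $s_{ij}$ reaches $\delta$ before time $t$ tends to zero with $\delta$. The same then holds for every absolutely continuous initial law.

Outside this event the regularized process solves (3). Hence there are no collisions, the laws converge in total variation, and Fatou's lemma completes the proof. ∎

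## 4. Convergence and local equilibrium

### 4.1. The entropy balance

Proposition 12 in the Appendix provides a function $g(t,x,r)$ with $|g|\le C(1+|r|)$ and $|g'|\le C$, where $g'=\partial_rg$. It satisfies

$$
g'-g\,\frac{V'-\tau}{\theta}=\partial_xv\,\frac{V'-\tau}{\theta}-\partial_t\log\rho,\qquad \int g\rho=0,\qquad \int g'\rho=\mu:=-\frac{\partial_t\theta}{2\theta}. \tag{7}
$$

We write $g_i=g(t,i/N,r_i)$, define $g_i'$ in the same way, and put $\beta=\partial_x\theta/\theta^2$.

**Lemma 7.** *One has*

$$
h(t)+4\gamma\int_0^t\mathcal E\,ds=\int_0^t\mathbb E\,\mathcal D\,ds,\qquad \mathcal D=\frac1N\sum_i(w_i+y_i)+O(\bar e/N), \tag{8}
$$

*where*

$$
w_i=g_i'-\frac{g_if_i}{\theta_i}+\frac{\mu_i}{\theta_i}(u_i^2-\theta_i)+\beta_i\,u_{i-1}f_i .
$$

*The term $y_i$ vanishes for odd $i$. For even $i$, it depends only on the momenta of block $i$, has zero mean over the direction of $q_i$, and satisfies $|y_i|\le C\sum_{j=i}^{i+3}e_j$. Moreover $\mathbb E_Gw_i=0$ and $\mathbb E_Gy_i=O(1/N)$.*

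*Proof.* By (5), the first identity holds with

$$
\mathcal D=-\Big(\frac1N\partial_t+L+\gamma\sum_\alpha R_\alpha^2\Big)\log G_t .
$$

Up to a constant, $\log G_t=\sum_i(\tau_ir_i+v_ip_i-e_i)/\theta_i$. We have $Le_i=p_iV'(r_{i+1})-p_{i-1}V'(r_i)$. Summation by parts gives

$$
-L\log G_t=\frac1N\sum_i\Big[\partial_x\Big(\frac\tau\theta\Big)_ip_{i-1}+\partial_x\Big(\frac v\theta\Big)_iV'(r_i)-\partial_x\Big(\frac1\theta\Big)_ip_{i-1}V'(r_i)\Big]+O(\bar e/N).
$$

Substitute $p_{i-1}=v_i+u_{i-1}+O(1/N)$ and $V'(r_i)=\tau_i+f_i$. The constant term is $\partial_x(v\tau/\theta)_i$, whose average over $i$ is $O(1/N)$. The other terms are

$$
\Big(\frac{\partial_x\tau}{\theta}\Big)_iu_{i-1}+\Big(\frac{\partial_xv}{\theta}\Big)_if_i+\beta_iu_{i-1}f_i .
$$

Since $\partial_tv=\partial_x\tau$,

$$
-\partial_t\log\nu_{t,i/N}=-\partial_t\log\rho_i(r_i)-\Big(\frac{\partial_x\tau}{\theta}\Big)_iu_i+\frac{\mu_i}{\theta_i}(u_i^2-\theta_i).
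$$

After another summation by parts, the terms containing $\partial_x\tau$ cancel up to $O(\bar e/N)$. By (7), what remains is $w_i$. It is centered, because $(g'-g(V'-\tau)/\theta)\rho=(g\rho)'$.

The noise contributes, for even $i$,

$$
y_i=-\gamma N\sum_kX_{k,i}^2\sum_{j=i}^{i+3}\frac{v_jp_j-p_j^2/2}{\theta_j}.
$$

The inner sum is annihilated by $X_{k,i}$ if $(v_j,\theta_j)$ is replaced by $(v_i,\theta_i)$. The difference between the parameters is $O(1/N)$, which gives the bound on $y_i$. Its mean over the direction of $q_i$ vanishes because $\sigma_k$ is divergence free. Finally, the same replacement makes the Gaussian law of the block invariant under rotations of $q_i$, and it changes $\mathbb E_Gy_i$ by $O(1/N)$. ∎

In particular $|\mathcal D|\le C\bar e$, and so

$$
h\le C,\qquad \gamma\int_0^T\mathcal E\,dt\le C. \tag{9}
$$

### 4.2. Decomposition of the entropy production

Let $I_i=\{i-\ell,\dots,i+\ell-1\}$, and let $\mathsf A_i$ be the average over all permutations of the momenta in $I_i$. Define

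$$
\bar p_i=\frac1{2\ell}\sum_{j\in I_i}p_j,\qquad \hat\theta_i=\frac1{2\ell-1}\sum_{j\in I_i}(p_j-\bar p_i)^2,\qquad \hat\tau_i=\frac1{2\ell}\sum_{0<|j-i|\le\ell}V'(r_j),
$$

$$
\chi_i=\frac1{2\ell}\sum_{n=1}^\ell\sum_{k=0}^{n-1}(p_{i+k}-p_{i-1-k}).
$$

The coefficients of $\chi_i$ sum to zero, and those of $p_i$ and $p_{i-1}$ are $1/2$ and $-1/2$. For distinct $j,k\in I_i$ one has $\mathsf A_i(p_j^2)-\mathsf A_i(p_jp_k)=\hat\theta_i$. Together with a telescoping sum for $L\chi_i$, this gives

$$
\mathsf A_i\chi_i=0,\qquad \mathsf A_i\big[(p_i-p_{i-1})\chi_i\big]=\hat\theta_i,\qquad L\chi_i=\hat\tau_i-V'(r_i). \tag{10}
$$

Let $\kappa:\mathbb R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. Set

$$
\kappa_i=\kappa\Big(\ell^{-4}\sum_{|j-i|\le\ell+4}e_j\Big),\qquad \phi_i=\frac{\kappa_i\,g_i\,\chi_i}{\theta_i},\qquad Y=\frac1N\sum_i\phi_i .
$$

The energy current through the ends of this window does not involve the momenta in $I_i$. So both $\kappa_i$ and $L\kappa_i$ are invariant under their permutations, and (10) yields

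$$
\mathsf A_i\phi_i=0,\qquad \mathsf A_iL\phi_i=\kappa_i\Psi_i,\qquad \Psi_i:=\frac{g'_i\hat\theta_i+g_i\big(\hat\tau_i-V'(r_i)\big)}{\theta_i}. \tag{11}
$$

On the support of $\kappa_i$, all the variables of the window are $O(\ell^2)$. By Proposition 12, the functions $\phi_i$ and $\partial_t\phi_i$, their first derivatives in $(r,p)$, and the second derivatives of $\phi_i$ in $(r,p)$ are bounded by $K$. The fields $L$ and $R_\alpha$ are local and Lipschitz. Hence, for $A,A'\in\{L\}\cup\{R_\alpha\}$,

$$
|\partial_tY|+|AY|+|\partial_tAY|+|AA'Y|\le K\bar e. \tag{12}
$$

**Lemma 8.** *One has $\mathcal D=LY+W+\mathcal R$, where*

$$
W=\frac1N\sum_i\Big[(1-\mathsf A_i)(\kappa_iw_i-L\phi_i)+\kappa_iy_i\Big],\qquad \mathbb E|\mathcal R|\le C\Big(h+\frac1\ell\Big).
$$

It is essential that this constant $C$ does not depend on $\ell$.

*Proof.* Let $Q_i=\mathsf A_iw_i-\Psi_i$. By (8) and (11),

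$$
\mathcal R=\frac1N\sum_iQ_i+\frac1N\sum_i(1-\kappa_i)(w_i+y_i-Q_i)+O(\bar e/N).
$$

*Step 1. The quadratic terms.* Put $s_i=(2\ell)^{-1}\sum_{j\in I_i}(p_j-v_i)^2$. Then $\hat\theta_i=s_i-(\bar p_i-v_i)^2+O(s_i/\ell)$, and a direct computation gives

$$
Q_i=-\frac{g_i'-\mu_i}{\theta_i}(s_i-\theta_i)-\frac{g_i}{\theta_i}(\hat\tau_i-\tau_i)+\beta_if_i(\bar p_i-v_i)+\frac{g_i'}{\theta_i}(\bar p_i-v_i)^2+O\Big(\frac{s_i+e_i}{\ell}\Big).
$$

Replace $s_i-\theta_i$, $\hat\tau_i-\tau_i$ and $\bar p_i-v_i$ by the window averages of $u_j^2-\theta_j$, $f_j$ and $u_j$, respectively. This changes $N^{-1}\sum_iQ_i$ by $O(\ell\bar e/N)$. In the fourth term, bound $|g'_i|/\theta_i$ by a constant and expand the square.

We obtain four bilinear sums $N^{-1}\sum b_{ij}\xi_i\xi_j'$, with $|b_{ij}|\le1/\ell$ and $|i-j|\le2\ell$. Their diagonal terms contribute $O(\bar e/\ell)$. By (7), the variables $g_i$ and $g_i'-\mu_i$ are centered, and the latter is bounded. So Proposition 13(c) applies to each sum, and

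$$
\mathbb E\Big|\frac1N\sum_iQ_i\Big|\le C(h+1/\ell).
$$

*Step 2. The large energies.* We have

$$
|w_i|+|y_i|+|Q_i|\le C\sum_jk_{ij}e_j,\qquad k_{ij}=\mathbf 1_{|i-j|\le3}+\ell^{-1}\mathbf 1_{|i-j|\le\ell}.
$$

The row and column sums of $(k_{ij})$ are bounded. If $\kappa_i\ne1$, some site within distance $\ell+4$ of $i$ has energy larger than $\ell^2$. Using $e_j\le\ell+e_j\mathbf 1_{e_j>\ell}$, we get

$$
\sum_i(1-\kappa_i)\sum_jk_{ij}e_j\le C\ell^2\,\#\{j:e_j>\ell^2\}+C\sum_je_j\mathbf 1_{e_j>\ell}\le C\sum_je_j\mathbf 1_{e_j>\ell}.
$$

Proposition 13(b) completes the proof. ∎

### 4.3. The exceptional event

**Definition 9.** An average $U=N^{-1}\sum_i\xi_i$ is *$a$-centered* if each $\xi_i$ depends only on the sites within distance $2\ell$ of $i$, and

$$
\Pi_a\xi_i=0,\qquad \xi_i^2\le K\sum_{|j-i|\le2\ell}e_j .
$$

Each $R_{(a,k)}Y$ is $a$-centered, because $\Pi_aR_{(a,k)}=0$. We claim that each of $Y$ and $W$ is the sum of a $0$-centered and a $1$-centered average.

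For the terms $\kappa_iy_i$ this follows from Lemma 7, since $\kappa_i$ does not depend on the direction of $q_i$. All other terms have the form $(1-\mathsf A_i)\xi$; this includes $\phi_i$, by (11).

Write a permutation $\pi$ of $I_i$ as a product of at most $2\ell^2$ adjacent transpositions. By telescoping, $\xi-\xi\circ\pi$ is a sum of at most $2\ell^2$ functions, each of which is odd under one exchange $p_j\leftrightarrow p_{j+1}$. The pair $\{j,j+1\}$ lies in a block of one of the two families. The exchange acts orthogonally on the vector $q$ of that block, so the corresponding $\Pi_a$ annihilates the odd function. Averaging over $\pi$ proves the claim.

We have thus obtained $2m+4$ centered averages. Let $\eta=N^{-1/4}$, and let $\mathcal B=\mathcal B_t$ be the event that at least one of them exceeds $\eta$ in absolute value. On $\mathcal B^c$,

$$
|Y|\le2\eta,\qquad |W|\le2\eta,\qquad |R_\alpha Y|\le\eta\quad\text{for all }\alpha. \tag{13}
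$$

**Lemma 10.** *There is $C_0\ge1$, depending only on $m$ and $\lambda_2$, such that*

$$
\mathbb P(\mathcal B)\le C_0\,\mathcal E+KN^{-1/2}.
$$

*Proof.* Let $U=N^{-1}\sum\xi_i$ be $a$-centered. If $|i-j|>4\ell+3$, then $\xi_i$ and $\xi_j$ involve disjoint sets of blocks of family $a$, so $\Pi_a(\xi_i\xi_j)=0$. Therefore

$$
\Pi_aU^2\le\frac{C\ell}{N^2}\sum_i\Pi_a\xi_i^2\le\frac{K\bar e}{N}.
$$

Let $\psi=\sqrt{F_t}$. The function $(\Pi_a\psi)^2$ is invariant under $\Pi_a$ and bounded by $\Pi_aF_t$. By Lemma 6,

$$
\mathbb P(|U|>\eta)\le2\int(\psi-\Pi_a\psi)^2+\frac2{\eta^2}\int(\Pi_a\psi)^2\,\Pi_aU^2\le\frac{2\mathcal E}{\lambda_2}+\frac2N+\frac{K\,\mathbb E\bar e}{N\eta^2}.
$$

Now sum over the $2m+4$ averages. ∎

The noise acts only on the momenta. The next lemma transfers the information to the springs: the drift of $Y$ must be small when $Y$ and its noise coefficients are all small.

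**Lemma 11.** *If $2m\eta\le1$, then*

$$
\int_0^T\mathbb E\big[\,|LY|\,;\mathcal B^c\big]\,dt\le KN^{-1/16}.
$$

*Proof.* Let $\omega$ be smooth, bounded and nondecreasing, with $\omega'$ bounded and equal to $1$ on $[-2,2]$. Consider

$$
\Phi=\eta\,\omega(Y/\eta)\,\kappa(S/\eta)\,LY,\qquad S=\sum_\alpha(R_\alpha Y)^2 .
$$

On the support of $\kappa(S/\eta)$ we have $|R_\alpha Y|\le\sqrt{2\eta}$. The chain rule and (12) give

$$
|\Phi|+|\partial_t\Phi|\le K\bar e^{\,2},\qquad |R_\alpha\Phi|\le K\sqrt\eta\,\bar e^{\,2},
$$

$$
L\Phi\ge\omega'(Y/\eta)\,\kappa(S/\eta)\,(LY)^2-K\sqrt\eta\,\bar e^{\,2}.
$$

The factor $\omega'\kappa$ is nonnegative, and by (13) it equals $1$ on $\mathcal B^c$. By (5),

$$
\mathbb E\,L\Phi=\frac1N\Big(\frac d{dt}\mathbb E\Phi-\mathbb E\,\partial_t\Phi\Big)+2\gamma\sum_\alpha\int\sqrt F\;R_\alpha\Phi\;R_\alpha\sqrt F .
$$

The last term is at most $K\gamma\sqrt{\eta\,\mathcal E}$. Integrating in time and using (9) and $\gamma\le1$, we obtain

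$$
\int_0^T\mathbb E\big[(LY)^2;\mathcal B^c\big]\,dt\le\frac KN+K\sqrt\eta\le KN^{-1/8}.
$$

The Cauchy–Schwarz inequality gives the statement. ∎

### 4.4. Quantitative estimates

*Proof of Theorem 1.* By (9) we may assume that $N$ is large. We split $\mathbb E\mathcal D$ according to the event $\mathcal B$.

By Lemma 7, $\mathcal D=U+O(\bar e/N)$, where $U$ is an average of the type considered in Proposition 13(a). Take $\delta=\gamma/C_0$. That proposition and Lemma 10 give

$$
\mathbb E[\mathcal D;\mathcal B]\le\delta\,\mathbb P(\mathcal B)+\mathbb E(|U|-\delta)_++\frac CN\le\gamma\,\mathcal E+KN^{-1/2}+\frac C\gamma\Big(h+\frac1N\Big).
$$

On the complement, Lemma 8 and (13) give

$$
\mathbb E[\mathcal D;\mathcal B^c]\le\mathbb E\big[|LY|;\mathcal B^c\big]+2\eta+C\Big(h+\frac1\ell\Big).
$$

Insert both bounds in (8). The term $\gamma\mathcal E$ is absorbed by the left side, and Lemma 11 yields

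$$
h(t)\le\frac C\gamma\int_0^t\Big(h+\frac1N\Big)ds+C\ell^{n_0}N^{-1/16}+\frac C\ell .
$$

Choose $c_*=1/(16(n_0+1))$ and $\ell=\lfloor N^{c_*}\rfloor$. Gronwall's lemma, applied to $h+1/N$, gives $h(t)\le Ce^{Ct/\gamma}N^{-c_*}$. Finally let $\varepsilon\to0$, as explained in Section 2.3. ∎

*Proof of Corollary 2.* We have $\mathbb E_G\xi_i=\langle\xi\rangle_{t,i/N}+O(1/N)$. Hence $\Delta_N=|U|+O(1/N)$, with $U$ as in Proposition 13(a). For $0<\delta\le1$ this gives

$$
\mathbb E\Delta_N\le\delta+\frac C\delta\Big(h+\frac1N\Big).
$$

Since $h\le C$, optimizing in $\delta$ gives $\mathbb E\Delta_N\le C\sqrt{h+1/N}$, and Theorem 1 applies. Along $N=4n^k$ these expectations are summable. Therefore $\sum_n\mathbb E[\Delta_N|B]$ is almost surely finite. ∎

## Appendix

**Proposition 12.** *There is a smooth function $g$ satisfying (7), with $|g|\le C(1+|r|)$ and $|g'|\le C$. The functions $g''$, $\partial_tg$ and $\partial_tg'$ grow at most polynomially in $r$, with an absolute degree. All bounds are uniform in $(t,x)$.*

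*Proof.* For large $|r|$, the function $V'-\tau$ has the sign of $r$ and is at least $c|r|$ in absolute value. Hence, if $\int\xi\rho=0$ and $|\xi|\le(1+|r|)^k$, integrating over the nearer tail gives

$$
\Big|\frac1{\rho(r)}\int_{-\infty}^r\xi\rho\Big|\le C(1+|r|)^{k-1}. \tag{14}
$$

Define $g_0=-\rho^{-1}\int_{-\infty}^r\partial_t\rho$ and $g=g_0-\partial_xv$. The identity $(g_0\rho)'=-\partial_t\rho$ gives the differential equation in (7). Since $\partial_t\log\rho$ is an affine combination of $r$ and $V(r)$, (14) shows that $g$ grows at most linearly.

Differentiating the equation in $r$ gives $(g'\rho)'=\xi\rho$, where

$$
\xi=\frac{g_0V''}{\theta}-\partial_r\partial_t\log\rho=O(1+|r|).
$$

By the equation, $g'$ has polynomial growth, so $\int\xi\rho=0$. Then (14) shows that $g'$ is bounded. The other growth bounds follow from the equation and from (14) applied to $\partial_t^2\rho/\rho$.

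It remains to compute the two means. By (2),

$$
\int g_0\rho=\int r\,\partial_t\rho=\partial_t\mathfrak r=\partial_xv,
$$

so $\int g\rho=0$. Also $\mathfrak e=\int V\rho+\theta/2+v^2/2$, so (2) gives $\int V\partial_t\rho=\tau\partial_xv-\partial_t\theta/2$. Two integrations by parts yield

$$
\int g'\rho=\frac1\theta\int g_0(V'-\tau)\rho=\frac1\theta\int(V-\tau r)\,\partial_t\rho=-\frac{\partial_t\theta}{2\theta}. \qquad ∎
$$

**Proposition 13.** *The following estimates hold.*

*(a) Let $\xi_i$ be centered under $G_t$, depend only on the sites within a fixed distance $d$ of $i$, and be bounded by $C$ times their energy. Then $U=N^{-1}\sum_i\xi_i$ satisfies*

$$
\mathbb E(|U|-\delta)_+\le \frac C\delta\Big(h+\frac1N\Big),\qquad 0<\delta\le1 .
$$

*(b) One has $\mathbb E\,N^{-1}\sum_je_j\mathbf 1_{e_j>\ell}\le C(h+e^{-c\ell})$.*

*(c) Let $\xi_i,\xi_i'$ be functions of $(r_i,p_i)$, centered under $G_t$. Assume that either $|\xi_i|,|\xi'_i|\le C\sqrt{e_i}$, or $|\xi_i|\le C$ and $|\xi_i'|\le Ce_i$. Let $|b_{ij}|\le1/\ell$, with $b_{ij}=0$ unless $0<|i-j|\le2\ell$. Then*

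$$
\mathbb E\Big|\frac1N\sum_{i,j}b_{ij}\xi_i\xi_j'\Big|\le C\Big(h+\frac1\ell\Big).
$$

*Proof.* We use $\mathbb E_G\exp(ce_i)\le C$ and the entropy inequality

$$
\mathbb E\,X\le\frac1s\Big(h+\frac1N\log\mathbb E_Ge^{sNX}\Big),\qquad s>0 .
$$

(a) Divide the sites into $4d+1$ classes, within each of which the $\xi_i$ are independent. Hölder's inequality gives $\mathbb E_Ge^{sNU}\le e^{C_1Ns^2}$ for $|s|\le1/C_1$, with a suitable $C_1$. For $s=\delta/C_1$ it follows that $\mathbb E_Ge^{sN(|U|-\delta)_+}\le3$.

(b) For a small fixed $s$, one has $\mathbb E_G\exp(se_j\mathbf 1_{e_j>\ell})\le1+Ce^{-c\ell}$, and the sites are independent.

(c) We use decoupling, as in [17]. Let $A$ be a uniformly random set of sites, and put $m_j=\sum_{i\in A}b_{ij}\xi_i$. The sum $\sum b_{ij}\xi_i\xi_j'$ is the average over $A$ of $4\sum_{j\notin A}m_j\xi'_j$.

The bound $\mathbb E_Ge^{z\xi_j'}\le e^{Cz^2}$ holds for all $z$ in the first case. In the second case it holds for $|z|\le c$, which is enough because $|m_j|\le C$. By Jensen's inequality and integration over the sites outside $A$, for $|s|$ small,

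$$
\mathbb E_G\exp\Big(s\sum_{i,j}b_{ij}\xi_i\xi'_j\Big)\le\max_A\,\mathbb E_G\exp\Big(Cs^2\sum_jm_j^2\Big).
$$

Each $m_j$ is a sum of independent sub-Gaussian variables and satisfies $\mathbb E_Ge^{c\ell m_j^2}\le2$. Divide the sites into $9\ell$ classes, each consisting of sites at mutual distance larger than $4\ell$. Within a class the $m_j$ are independent. For a small $s$ that does not depend on $\ell$, Hölder's inequality bounds the right side by $2^{N/(9\ell)}$. Using this for $s$ and $-s$ in the entropy inequality gives the claim. ∎
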